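\documentclass[a4paper]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\title{Rationality of cofinite subalgebras of vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand\cala{\mathcal{A}}
\newcommand\calb{\mathcal{B}}
\newcommand\calc{\mathcal{C}}
\newcommand\calt{\mathcal{T}}
\newcommand\caly{\mathcal{Y}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\id{\mathrm{id}}
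\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rep}{Rep}
\DeclareMathOperator{\rmz}{Z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}

\begin{document}
\maketitle

\begin{abstract}
We show that a simple conformal subalgebra $W$ of a strongly rational vertex operator algebra $V$ is $C_2$-cofinite if and only if $V$ is $C_1$-cofinite as a $W$-module. We show that such a subalgebra is strongly rational whenever the irreducible $V$-modules other than $V$ have positive weights. In particular, if $V$ is holomorphic, then the representation category of $W$ is the center of a fusion category. No group action, unitarity or complete reducibility over $W$ is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

A finite group $G$ of symmetries of a rational chiral conformal field theory determines a subtheory, formed by the invariant fields, and a $G$-braided tensor category, formed by the twisted representations. The representation category of the subtheory is recovered from the latter by equivariantization \cite{Mue,McR1}. This picture motivates the crossed center construction of Oikawa \cite{Oik}. It is expected to persist when the group is replaced by a fusion category. The subtheory is then the primary object, and the center construction describes its representations provided that it is again rational.

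For conformal nets, Longo \cite{Lon} proved that complete rationality passes to subnets of finite index. For vertex operator algebras, most of the progress concerns the fixed-point subalgebras $V^G$ of a strongly rational algebra $V$. Their strong rationality was proved for solvable $G$ by Miyamoto \cite{Mi15} and Carnahan and Miyamoto \cite{CM}. McRae \cite{McR1} reduced the general case to $C_2$-cofiniteness, which was recently established by Riesen \cite{Rie}. See also Gu and Sun \cite{GS} for relative $C_1$-conditions and permutation orbifolds.

Much less is known without a group. It is expected that a conformal subalgebra $W \subset V$ is strongly rational if $V$ is a finite direct sum of simple $W$-modules. McRae \cite[Section 1.1]{McR3} describes this problem as wide open. His general criterion \cite{McR2} takes three properties as hypotheses: that $W$ is $C_2$-cofinite, that its module category is rigid, and that $V$ has nonzero dimension in this category.

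In this article, we derive these properties from one linear condition. We call $W$ \emph{cofinite} in $V$ if the vectors $a_{(-1)}v$, with $a \in W$ of positive weight and $v \in V$, span a subspace of finite codimension. This is the counterpart of a module-finite extension of graded rings. We show that \emph{a simple conformal subalgebra of a strongly rational vertex operator algebra is $C_2$-cofinite if and only if it is cofinite}, and that its module category is then rigid. Suppose moreover that the irreducible $V$-modules other than $V$ have positive weights, as they do for holomorphic, lattice and integrable affine algebras. Then we show that \emph{the strongly rational conformal subalgebras of $V$ are exactly the simple cofinite ones} (Theorem \ref{theorem_main}).

Two questions are left open. We do not prove that a finite decomposition of $V$ into simple modules implies cofiniteness. For $V$ with positive weights, our result shows that the expectation above is equivalent to this implication. Also, if the positivity of the weights is dropped, then we obtain strong rationality exactly when the dimension of $V$ over $W$ is nonzero, and we do not know whether this dimension can vanish.

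The proof has three steps, which follow the preliminaries in Section \ref{section_preliminaries}. In Section \ref{section_rigidity}, we show that the $C_1$-cofinite modules with $C_1$-cofinite contragredients form a rigid abelian category. The main tool is a counting argument of Etingof and Penneys \cite{EP}. In Section \ref{section_finiteness}, we use a commutative algebra in the center of this category to show that the category is finite. In Section \ref{section_equations}, we use $p$-curvature to show that finiteness forces the differential equations attached to any character of $W/C_2(W)$ to be regular at infinity. In Section \ref{section_main}, we combine these results.

\section{Preliminaries}
\label{section_preliminaries}

In this section, we fix the terminology and recall the results on vertex operator algebras that we use. For tensor categories we follow \cite{EGNO}, so that a \emph{tensor category} is a rigid abelian monoidal category that is locally finite and has a simple unit. We write $XY$ for $X \otimes Y$ and $X^n$ for a tensor power, and we suppress associators. A braiding is denoted by $c$. In a braided category we write $X^*$ for both duals of $X$. A module $(N,\rho)$ over a commutative algebra $A$ is \emph{local} if $\rho\, c_{N,A} c_{A,N} = \rho$.

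All vertex operator algebras are over $\CC$ and of CFT type, and $Y(a,z) = \sum_n a_{(n)} z^{-n-1}$. A \emph{module} is a grading-restricted generalized module, $M'$ denotes the contragredient of $M$, and $\rep W$ denotes the category of $W$-modules. Intertwining operators may be logarithmic.

For $n \ge 2$, let $C_n(W)$ be the span of the vectors $a_{(-n)}b$ with $a,b \in W$. Then $R_W \coloneqq W/C_2(W)$ is a graded commutative algebra with product $a_{(-1)}b$. If it is finite dimensional, then $W$ is called \emph{$C_2$-cofinite}, and every $C_n(W)$ has finite codimension \cite{GN}. An algebra is \emph{strongly rational} if it is simple, self-contragredient, $C_2$-cofinite and rational. We call a strongly rational algebra \emph{positive} if its irreducible modules other than itself have positive lowest weights.

\begin{definition}
For a $W$-module $M$, let $C_1(M)$ be the span of the vectors $a_{(-1)}v$ with $a \in W$ of positive weight and $v \in M$. Put $d(M) \coloneqq \dim M/C_1(M)$. Let $\calc$ be the category of \emph{$C_1$-cofinite} $W$-modules, i.e.\ those with $d(M) < \infty$. A conformal subalgebra $W \subset V$ (i.e.\ a subalgebra with the same conformal vector) is \emph{cofinite} if $V \in \calc$.
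\end{definition}

Note that $\calc$ is closed under quotients and finite direct sums.

\begin{theorem}
\label{theorem_fusion}
Let $W$ be a vertex operator algebra.
\begin{enumerate}
\item (\cite{Nah,Mi14}) Let $M_1, M_2 \in \calc$. If a lower-bounded generalized module $N$ is spanned by the coefficients of an intertwining operator of type $\binom{N}{M_1\, M_2}$, then $N \in \calc$ and $d(N) \le d(M_1)d(M_2)$.
\item (\cite{Hu25}) The category $\calc$ is a vertex tensor category, and in particular a braided monoidal category with unit $\one = W$. The product $M_1M_2$ is the target of the universal intertwining operator.
\item (\cite{HKL,CKM}) If $W$ is cofinite in $V$, then $V$ is a commutative algebra in $\calc$. Its local modules in $\calc$ are the $V$-modules that lie in $\calc$, with the same morphisms.
\end{enumerate}
\end{theorem}

By the universal property, $\otimes$ preserves surjections, and a morphism out of $MN$ factors through $(M/K)N$ if and only if its intertwining operator vanishes on the submodule $K \subset M$. Using the braiding, we see that for every morphism out of $M_1 \cdots M_n$ and every $i$ there is a largest submodule of $M_i$ that can be factored out. We call it the \emph{kernel in the $i$-th slot}.

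Suppose that $W$ is simple and self-contragredient. The symmetries of intertwining operators \cite{FHL} give a natural isomorphism $\Hom(MN,\one) \cong \Hom(M,N')$. We call a pairing $e : MN \to \one$ \emph{nondegenerate} if its kernels in both slots vanish. By naturality, this means that $M \to N'$ is an isomorphism. In this case, composition with $e$ gives bijections
\begin{equation}
\label{eq_pairing}
\Hom(Z,M) \cong \Hom(ZN,\one), \qquad \Hom(Z,N) \cong \Hom(MZ,\one)
\end{equation}
for all $Z \in \calc$. Moreover, a nonzero morphism $M \to W$ is surjective, and so it induces a nonzero map $M/C_1(M) \to W/C_1(W) = \CC$. Therefore,
\begin{equation}
\label{eq_growth}
\dim \Hom(M_1 \cdots M_n, \one) \le d(M_1) \cdots d(M_n).
\end{equation}

These remarks apply to a simple conformal subalgebra $W$ of a strongly rational algebra $V$. Indeed, the invariant form of $V$ is nonzero on $W$ and hence nondegenerate on $W$. Thus $W$ is self-contragredient, and there is a $W$-linear orthogonal projection $E : V \to W$. If $W$ is cofinite and $\mu$ is the multiplication of $V$, then the pairing $E\mu$ corresponds to the invariant form and is nondegenerate.

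Finally, we recall three results of McRae. For rigid $M$, let $h_{M,X} \in \End(X)$ be the open Hopf link, i.e.\ the partial trace over $M$ of the double braiding. It satisfies $h_{MN,X} = h_{M,X}h_{N,X}$ and $h_{M,\one} = \dim_W M$, the categorical dimension. Put $q = e^{2\pi i \tau}$ and $\ch_M(\tau) = \tr_M q^{L_0 - \mathsf{c}/24}$, where $\mathsf{c}$ is the central charge.

\begin{theorem}
\label{theorem_mcrae}
Let $W$ be simple, self-contragredient and $C_2$-cofinite, and suppose that $\rep W$ is rigid.
\begin{enumerate}
\item (\cite[Main Theorem 1]{McR3}) $\rep W$ is a factorizable finite ribbon category.
\item (\cite{McR3}, the $S$-transformation formula in the proof of Main Theorem 1) There are finitely many modules $X_\alpha$ with pseudo-traces $\tr_\alpha$ such that, for every module $M$,
\[
\ch_M(-1/\tau) = \sum_\alpha \tr_\alpha \bigl( h_{M,X_\alpha} q^{L_0 - \mathsf{c}/24} \bigr).
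\]
\item (\cite{McR2}) If $W$ is a conformal subalgebra and a direct summand of a strongly rational algebra $V$ with $\dim_W V \neq 0$, then $W$ is strongly rational.
\end{enumerate}
\end{theorem}

Here a pseudo-trace \cite{Mi04} is a convergent sum over the generalized weight spaces. The weights are rational, and the weight $\lambda$ contributes $q^{\lambda - \mathsf{c}/24}$ times a polynomial in $\tau$ of bounded degree.

\section{Rigidity for $C_1$-cofinite modules}
\label{section_rigidity}

In this section, $W$ is simple and self-contragredient, and $\calt$ denotes the category of modules $M$ such that both $M$ and $M'$ lie in $\calc$. We show that $\calt$ is a tensor category (Theorem \ref{theorem_tensor}).

Etingof and Penneys \cite{EP} proved the rigidity of non-negligible objects by comparing the exponential growth of hom spaces with the factorial number of permutations. We combine their idea with a form of McRae's rigidity criterion \cite{McR3}. For $C_2$-cofinite $W$, the next lemma is the rigidity conjectured by Huang (see \cite[Section 1.1]{McR3}); we claim no priority for that case.

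\begin{lemma}
\label{lemma_dual}
An object $X \in \calc$ has a dual in $\calc$ if and only if $X \in \calt$, and then $X^* \cong X'$.

\begin{proof}
An evaluation map is nondegenerate by the conjugate equations, so $X^* \cong X'$ if $X^*$ exists. Conversely, let $X \in \calt$. Since duals pass to direct summands, we may replace $X$ by $X \oplus X'$ and assume that there is a nondegenerate pairing $e : XX \to \one$. Put
\[
N \coloneqq XX, \qquad l \coloneqq \id \otimes e : NX \to X, \qquad r \coloneqq e \otimes \id : XN \to X.
\]
We have $e(\id \otimes l) = e \otimes e = e(r \otimes \id)$ on $XNX$. By \eqref{eq_pairing}, $l$ and $r$ therefore have the same kernel $K$ in the slot $N$. Let $\pi : N \to \bar{N} \coloneqq N/K$ be the quotient map.

First, we show that $e$ factors through $\pi$. Suppose not. Then $e(K) = \one$, so $(\pi,e) : N \to \bar{N} \oplus \one$ is surjective. For $2 \le j \le 2n$, let $b_j \coloneqq c_{X,X^{j-2}} \otimes \id \in \End(X^{2n})$, and let $e_j : X^{2n} \to X^{2n-2}$ be $b_j$ followed by $e$ in the positions $j-1,j$. We claim that a relation $\sum_j f_j e_j = 0$ with $f_j \in \Hom(X^{2n-2},\one)$ forces all $f_j$ to vanish.

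Otherwise, let $i$ be the largest index with $f_i \neq 0$. Compose the relation with $b_i^{-1}$, and regard the positions $i-1,i$ as a copy of $N$. For $j < i$, put $Z \coloneqq X^{i-j-1}$. Then $e_j b_i^{-1}$ acts on the positions $j-1, \dots, i-1$ as
\[
(e \otimes \id_Z)\, c_{X,XZ}^{-1} = (\id_Z \otimes e c_{X,X}^{-1})(c_{X,Z} \otimes \id_X).
\]
By \eqref{eq_pairing}, $e c_{X,X}^{-1} = e(\alpha \otimes \id)$ for some $\alpha \in \End(X)$. Hence $e_j b_i^{-1}$ meets our copy of $N$ only through $r$, and it factors through $\id \otimes \pi \otimes \id$. The relation now reads
\[
f_i (\id \otimes e \otimes \id) + g (\id \otimes \pi \otimes \id) = 0
\]
for some $g$. Since $\id \otimes (\pi,e) \otimes \id$ is surjective, $f_i = 0$. This proves the claim. It follows that
\[
\dim \Hom(X^{2n},\one) \ge (2n-1) \dim \Hom(X^{2n-2},\one)
\]
for all $n \ge 1$, which contradicts \eqref{eq_growth}. Thus $e = \bar{e}\pi$ for some $\bar{e}$.

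Next, we construct a coevaluation. The pairing $e(l \otimes \id) = e(\id \otimes r) : NN \to \one$ has kernel $K$ in both slots, so it induces a nondegenerate pairing $B$ on $\bar{N}$. By \eqref{eq_pairing}, there is $u : \one \to \bar{N}$ with $B(u \otimes \id) = \bar{e}$. If $\bar{l} : \bar{N}X \to X$ is induced by $l$, then this says $e(\bar{l}(u \otimes \id) \otimes \id) = e$. Hence $\bar{l}(u \otimes \id) = \id_X$.

The morphism $l \otimes \id = \id \otimes r : NN \to N$ kills $K$ in both slots and induces $m : \bar{N}\bar{N} \to N$. We have $m(u \otimes \pi) = \bar{l}(u \otimes \id) \otimes \id = \id_N$, so $\pi$ is an isomorphism. Thus $\mathrm{coev} \coloneqq \pi^{-1}u$ satisfies $(\id \otimes e)(\mathrm{coev} \otimes \id) = \id$. The other composite $z \coloneqq (e \otimes \id)(\id \otimes \mathrm{coev})$ then satisfies $e(z \otimes \id) = e$, so $z = \id$.
\end{proof}
\end{lemma}

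In particular, $\calt$ is closed under $\otimes$. To treat kernels, we use a braided substitute for Cramer's rule. Number the strands of the braid group $B_{n+1}$ by $0, \dots, n$. Let $s_j \in B_{n+1}$ move the $j$-th strand to the left end, passing over the other strands.

\begin{lemma}
\label{lemma_counting}
For $n \ge 0$, let $\phi_n$ be a linear map on $\CC B_n$. Suppose that $\phi_0 \neq 0$ and that the rank of $\phi_n$ grows at most exponentially. Then there are $n$, elements $\beta_0, \dots, \beta_n \in \CC B_n$ and an index $i$ such that $\phi_n(\beta_i) \neq 0$ and $\phi_{n+1}(\beta) = 0$, where
\[
\beta \coloneqq \sum_{j=0}^n (1 \otimes \beta_j) s_j.
\]

\begin{proof}
Otherwise, whenever the $\phi_n(\gamma_k)$ are linearly independent, so are the $\phi_{n+1}((1 \otimes \gamma_k)s_j)$ for all $k$ and $j$. The rank of $\phi_n$ is then at least $n!$.
\end{proof}
\end{lemma}

\begin{lemma}
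\label{lemma_abelian}
The image, the kernel and the cokernel of a morphism in $\calt$ lie in $\calt$.

\begin{proof}
The image $I$ of $X_1 \to X_2$ is a quotient of $X_1$, and $I'$ is a quotient of $X_2'$. So $I \in \calt$. Since cokernels are contragredient to kernels, it remains to show that the kernel of a surjection $\pi : X \to I$ in $\calt$ is the image of a morphism in $\calt$.

By \eqref{eq_growth}, Lemma \ref{lemma_counting} applies to the actions $\phi_n : \CC B_n \to \End(I^n)$. Put
\[
g \coloneqq (\id \otimes \pi^{\otimes n}) \beta : X^{n+1} \to X I^n,
\]
and let $\hat{g} : X^{n+1}(I^n)^* \to X$ correspond to $g$. Since $\beta$ vanishes on $I^{n+1}$, we have $\pi \hat{g} = 0$. Let $J \in \calc$ be the cokernel of $\hat{g}$, and let $\bar\pi : J \to I$ be induced by $\pi$. By construction,
\[
\sum_j (\id_J \otimes \beta_j \bar\pi^{\otimes n}) s_j = 0 \qquad \text{on } J^{n+1}.
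\]
The terms with $j \neq i$ kill $\ker \bar\pi$ in the $i$-th slot, and hence so does the term with $j = i$. Let $\gamma : J^n (I^n)^* \to \one$ correspond to $\beta_i \bar\pi^{\otimes n} \neq 0$. Then $\id_J \otimes \gamma$ kills $\ker \bar\pi$ in the first slot. Its intertwining operator is $(v,y) \mapsto e^{zL_{-1}} Y(\gamma(y),-z)v$, and we can choose $y$ so that $\gamma(y)$ is the vacuum. Hence $\ker \bar\pi = 0$, that is, $\ker \pi$ is the image of $\hat{g}$.
\end{proof}
\end{lemma}

We say that a tensor category has \emph{moderate growth} if $\dim \Hom(X_1^n, X_2 X_3^n)$ grows at most exponentially in $n$ for all objects $X_1, X_2, X_3$.

\begin{theorem}
\label{theorem_tensor}
The category $\calt$ is a braided tensor category of moderate growth.

\begin{proof}
By Lemmas \ref{lemma_dual} and \ref{lemma_abelian}, $\calt$ is rigid and abelian with a simple unit. So $\otimes$ is exact, and products of nonzero objects are nonzero. By \eqref{eq_growth}, the hom spaces are finite dimensional and satisfy the growth condition.

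It remains to show that every $X \in \calt$ has finite length. Suppose that $X$ has a filtration with nonzero successive quotients $X_1, \dots, X_\ell$. The braid group preserves the product filtration of $X^n$ and acts on the associated graded object $(\bigoplus_i X_i)^n$. Braids that send a fixed summand $X_{i_1} \cdots X_{i_n}$ to distinct summands are linearly independent. For $n = \ell m$ this gives
\[
\frac{(\ell m)!}{(m!)^\ell} \le \dim \End(X^{\ell m}) \le (d(X)d(X'))^{\ell m}.
\]
Letting $m \to \infty$, we obtain $\ell \le d(X)d(X')$.
\end{proof}
\end{theorem}

\section{Finiteness via the center}
\label{section_finiteness}

In this section, we show that finiteness passes from the local modules over a commutative algebra to the ambient category (Theorem \ref{theorem_finite}). The argument is modeled on the use of integrals for coideal subalgebras of Hopf algebras, cf.\ \cite{Skr}. The following lemma provides the integral.

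\begin{lemma}
\label{lemma_integral}
Let $L \neq 0$ be a commutative algebra in a braided tensor category of moderate growth. Let $M$ be a local $L$-module that is annihilated by no nonzero subobject of $L$. Then there is a nonzero $L$-linear morphism $M \to LZ$ for some object $Z$.

\begin{proof}
We work in the monoidal category of $L$-modules, in which the right action is defined by letting $L$ pass over the module. Write $\tilde{X} \coloneqq LX$ for a free module. For an $L$-module $N$, we have $\tilde{X} \otimes_L N = XN$ and $N \otimes_L \tilde{X} = NX$. The crossing in which $N$ passes over $X$ is an $L$-linear isomorphism between them, and it is natural in $N$. If $N$ is local, then it is also natural with respect to all $L$-linear morphisms between free modules, since the two composites differ only by a double braiding of $L$ with $N$ in front of the action.

Take a presentation $\tilde{K} \xrightarrow{m} \tilde{F} \xrightarrow{\pi} M \to 0$. The crossings give an action of $B_n$ on $\tilde{F}^n$. Apply Lemma \ref{lemma_counting} to
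\[
\phi_n(\gamma) \coloneqq \gamma\, m^{\otimes n} \in \Hom_L(\tilde{K}^n, \tilde{F}^n) = \Hom(K^n, LF^n).
\]
We get $\beta\, m^{\otimes (n+1)} = 0$ and $g \coloneqq \beta_i\, m^{\otimes n} \neq 0$. The first equation shows that
\[
f \coloneqq \beta\, (m^{\otimes i} \otimes \id_{\tilde{F}} \otimes m^{\otimes (n-i)})
\]
factors through $\tilde{K}^i \otimes_L M \otimes_L \tilde{K}^{n-i} \cong MK^n$.

We show that $f \neq 0$. In $(\pi \otimes \id)f$, the terms with $j \neq i$ vanish by naturality in the moving strand, because $\pi m = 0$. Since $M$ is local, the term with $j = i$ is a surjection onto $MK^n$ followed by $\id_M \otimes_L g$. If $\id_M \otimes_L g$ were zero, then the image of the nonzero morphism $K^n (F^n)^* \to L$ corresponding to $g$ would annihilate $M$. Thus $f$ gives a nonzero $L$-linear morphism $MK^n \to LF^{n+1}$, and we can take $Z = F^{n+1}(K^n)^*$.
\end{proof}
\end{lemma}

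Let $\calt$ be a braided tensor category. Let $(A,\mu)$ be a nonzero commutative algebra in $\calt$ that is \emph{Frobenius}, i.e.\ has a morphism $E : A \to \one$ such that $E\mu$ is an evaluation map. The half-braidings $c_{A,X}$ and $c_{X,A}^{-1}$ define two commutative algebras $A^+$ and $A^-$ in the center $\rmz(\calt)$. They centralize each other, so $H \coloneqq A^+A^-$ is a commutative Frobenius algebra in $\rmz(\calt)$. Let $\sigma$ denote its half-braiding.

We consider left $H$-modules in $\calt$. Since $\mu : H \to A$ is an algebra homomorphism in $\calt$, the object $A$ is an $H$-module. If $B$ is an $H$-module and $X_1, X_2 \in \calt$, then $X_1BX_2$ is an $H$-module via $\sigma_{X_1}$. The usual adjunctions that move $X_1$ or $X_2$ to the other side of a morphism preserve $H$-linearity.

The dual $B^*$ is a right $H$-module, which we turn into a left module by $\sigma_{B^*}$. Then $(X_1BX_2)^* \cong X_2^*B^*X_1^*$. By the Frobenius property and commutativity, $A^* \cong A$ and $H^* \cong H$ as $H$-modules, and the latter isomorphism lies in $\rmz(\calt)$.

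\begin{lemma}
\label{lemma_local}
The image of an $H$-linear morphism $X_1A \to AX_2$ is a local $A$-module.

\begin{proof}
Let $\rho^\pm$ denote the actions of $A^\pm$. On $AX_2$ we have $\rho^+ = \rho^-$. On $N = X_1A$ we have $\rho^+ = \rho^- c_{N,A}c_{A,N}$ by the commutativity of $A$. Both equations hold on the image.
\end{proof}
\end{lemma}

\begin{theorem}
\label{theorem_finite}
Let $A$ be a nonzero commutative Frobenius algebra in a braided tensor category $\calt$ of moderate growth. Suppose that the category of local $A$-modules is semisimple and has finitely many simple objects. Then $\calt$ is a finite tensor category.

\begin{proof}
For $X \in \calt$, consider the $H$-linear morphism
\[
\gamma_X \coloneqq (\id \otimes \mu \otimes \id)(\sigma_X \otimes \id)(\id_H \otimes \mathrm{coev}_X) : H \to XAX^*,
\]
and put $I \coloneqq \bigcap_X \ker \gamma_X$. Since $H$ has finite length, $I = \ker \gamma_Q$ for a single object $Q$. The formula
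\[
\gamma_{XQ} = (\id_X \otimes \gamma_Q \otimes \id)(\sigma_X \otimes \id)(\id_H \otimes \mathrm{coev}_X)
\]
shows that $\sigma_X(IX) \subset XI$. Thus $I$ is an ideal of $H$ in $\rmz(\calt)$, and it is proper because $\gamma_\one = \mu$. Hence $L \coloneqq H/I$ is a nonzero commutative algebra in $\rmz(\calt)$, and $\gamma_Q$ embeds $L$ into $QAQ^*$. Dually, we obtain an $H$-linear surjection $QAQ^* \to L^*$.

The $L$-module $L^*$ is local in $\rmz(\calt)$ because it is a submodule of $H^* \cong H$. Evaluation at the unit of $L$ shows that no nonzero subobject of $L$ annihilates it. Since $\rmz(\calt)$ has moderate growth, Lemma \ref{lemma_integral} gives a nonzero $H$-linear morphism $L^* \to LZ$. Using the half-braiding of $L^*$, we form the composite
\[
X(QAQ^*) \twoheadrightarrow XL^* \cong L^*X \to LZX \hookrightarrow (QAQ^*)ZX.
\]
It is $H$-linear, natural in $X$, and nonzero for every $X \neq 0$. By adjunction, so is the corresponding morphism
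\[
\lambda_X : (Q^*XQ)A \to A(Q^*ZXQ).
\]
Put $T \coloneqq AQ^*Z$. By Lemma \ref{lemma_local}, the image $N_X \subset TXQ$ of $\lambda_X$ is a local $A$-module.

If $X$ is simple, then $TXQ$ contains a simple local module $N$, so $X$ is a quotient of $T^*NQ^*$. There are finitely many such objects, each of finite length. Hence $\calt$ has finitely many simple objects.

Finally, we construct projective objects. The inclusion $N_\one \subset TQ$ corresponds to a nonzero morphism $\eps : T^*N_\one Q^* \to \one$. A surjection $U \to \one$ induces a surjection $N_U \to N_\one$ of local modules, which splits. Therefore $\eps$ lifts along every surjection $U \to \one$. Let $P$ be an indecomposable summand of $T^*N_\one Q^*$ on which $\eps$ is nonzero. For a surjection $g : U \to P$, there is $s : P \to U$ with $\eps g s = \eps|_P$. Then $gs$ is not nilpotent, so it is invertible by Fitting's lemma. Thus $P$ is projective, and every $X$ is a quotient of the projective object $XP$.
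\end{proof}
\end{theorem}

\section{Differential equations at infinity}
\label{section_equations}

In this section, $W$ is simple and self-contragredient, and $\chi : R_W \to \CC$ is an algebra homomorphism. We attach to $\chi$ systems of differential equations, which for the augmentation are of the type introduced by Huang \cite{Hu05}. In general they may be irregular at infinity. We show that this does not happen when the category $\calt$ of Section \ref{section_rigidity} is finite (Proposition \ref{proposition_regular}).

The weights of $M \in \calc$ lie in finitely many classes modulo $\ZZ$. Shifting each class, we obtain a grading $\deg$ of $M$ by nonnegative integers.

\begin{definition}
Let $r \ge 1$ and $M_0, \dots, M_r \in \calc$. Put $z_0 \coloneqq 0$, $z_{ij} \coloneqq z_i - z_j$ and $K \coloneqq \CC(z_1, \dots, z_r)$. Let $\calb = \calb(M_0, \dots, M_r)$ be the quotient of the $K$-vector space $K \otimes_\CC M_0 \otimes_\CC \dots \otimes_\CC M_r$ by the \emph{Ward identities}
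\begin{equation}
\label{eq_ward}
a_{(-1)}^{[i]} v = \chi(a) v + \sum_{j \neq i} \sum_{k \ge 0} z_{ij}^{-k-1} a_{(k)}^{[j]} v \qquad (a \in W,\ 0 \le i \le r),
\end{equation}
where $[i]$ indicates the action on $M_i$. Put $\nabla_i \coloneqq \partial_{z_i} + L_{-1}^{[i]}$ for $1 \le i \le r$, and $D \coloneqq \sum_i z_i \nabla_i$.
\end{definition}

Since $[L_{-1}, a_{(n)}] = (L_{-1}a)_{(n)} = -na_{(n-1)}$ and $\chi(L_{-1}a) = 0$, the operators $\nabla_i$ descend to a flat connection on $\calb$. Applying \eqref{eq_ward} to all $L_{-1}^m a$, we see that the Ward identities say precisely that the rational function
\begin{equation}
\label{eq_rational}
G_a(w;v) \coloneqq \chi(a) v + \sum_j \sum_{k \ge 0} (w - z_j)^{-k-1} a_{(k)}^{[j]} v
\end{equation}
has the Laurent expansion $Y^{[i]}(a, w - z_i)v$ at each $z_i$.

Choose graded complements $U_i$ of $C_1(M_i)$, and let $U$ be their tensor product. For $0 \le j < i \le r$, put $\eps \coloneqq z_{ij}$, and let $K'$ be the field of rational functions in the variables other than $z_i$. Put $\hat\calb \coloneqq \calb \otimes_K K'((\eps))$.

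\begin{lemma}
\label{lemma_rank}
Every homogeneous tensor $v$ is equal in $\calb$ to a combination of elements of $U$ whose coefficients are polynomials of degree at most $\deg v$ in the $z_{kl}^{-1}$. In particular, $\calb$ is finite dimensional. It is regular singular along $\eps = 0$, with exponents in $\CC$.

\begin{proof}
If $\wt a > 0$, then the term with $\chi(a)$ in \eqref{eq_ward} has smaller degree than the left-hand side, and the term with $z_{ij}^{-k-1}$ has degree smaller by $k+1$. The first statement follows by induction. Hence the elements $\eps^{\deg v}v$ span a $K'[[\eps]]$-lattice in $\hat\calb$, and it is stable under $\eps\nabla_i$. So the singularity is regular, and its exponents are constant because the connection is flat, see \cite[Chapter II]{Del}.
\end{proof}
\end{lemma}

Next, we describe the collision of two points. Suppose $r \ge 2$. Let $\calb'$, with operator $D'$, be the system over $K'$ obtained by omitting $z_i$ and placing the fusion product $M_iM_j$ at $z_j$.

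\begin{lemma}
\label{lemma_collision}
There are $\Omega \in \End(M_iM_j)$ and an isomorphism $\hat\calb \cong \calb'((\eps))$ that carries $D$ to $D' + \eps\partial_\eps + \Omega$.

\begin{proof}
We write tensors as $u \otimes v \otimes y$, where $u \in M_i$, $v \in M_j$, and $y$ lies in the tensor product of the remaining modules $M_l$. Let $\caly$ be the universal intertwining operator for $M_iM_j$. By universality, its monodromy is an automorphism of $M_iM_j$, which we write as $e^{2\pi i \Omega}$. Then $\eps^{-\Omega}\caly(u,\eps)v$ is a Laurent series. The commutator and iterate formulas for $\caly$ show that
\[
\Theta(u \otimes v \otimes y) \coloneqq \eps^{-\Omega} \caly(u,\eps)v \otimes y
\]
respects the Ward identities. So it defines a map $\Theta : \hat\calb \to \calb'((\eps))$. It carries $\eps\nabla_i$ to $\eps\partial_\eps + \Omega$, and $D$ to $D' + \eps\partial_\eps + \Omega$.

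By a \emph{solution} we mean a $K'((\eps))$-linear map into $\bigoplus_{s \in \CC/\ZZ} \eps^s K'((\eps))[\log \eps]$ that commutes with differentiation in $\eps$. Both sides of $\Theta$ are regular singular with complex exponents, so the dimensions of their spaces of solutions over $K'$ equal their ranks. It therefore suffices to show that $\Theta$ induces a bijection on solutions. The solutions of the target are the $\ell\, \eps^\Omega$ with $\ell \in \Hom_{K'}(\calb',K')$. They pull back to $\ell(\caly(u,\eps)v \otimes y)$, which determines $\ell$. We have to show that every solution $f$ of $\hat\calb$ has this form.

First, we bound the exponents of
\[
F(u,v;y) \coloneqq \eps^{\deg u + \deg v} f(u \otimes v \otimes y)
\]
from below, uniformly in homogeneous $u,v,y$. By Lemma \ref{lemma_rank}, the exponents $s$ that occur lie in finitely many classes modulo $\ZZ$, and $\re s + \deg y$ is bounded below. For fixed $y$, call a \emph{remainder} a finite sum of terms $gF(u',v';y')$ with $g \in \eps^h K'[[\eps]]$, $h \ge 1$ and $\deg y' < \deg y + h$. For $\wt a > 0$, the Ward identities at $z_i$ and $z_j$ give
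\[
F(a_{(-1)}u,v;y) \equiv \sum_{k \ge 0} F(u,a_{(k)}v;y), \qquad
F(u,a_{(-1)}v;y) \equiv \sum_{k \ge 0} (-1)^{k+1} F(a_{(k)}u,v;y)
\]
modulo remainders. Let $\vec{F}(y)$ be the vector of the $F(u,v;y)$ with $u$ and $v$ in bases of $U_i$ and $U_j$. By induction on $\deg u + \deg v$, every $F(u,v;y)$ is congruent to a complex linear combination of the entries of $\vec{F}(y)$. In particular, $\eps\partial_\eps \vec{F}(y) \equiv A_0\vec{F}(y)$ for a complex matrix $A_0$ independent of $y$.

Let $\kappa$ be the smallest real part of an eigenvalue of $A_0$. Suppose that an exponent $s$ with $\re s < \kappa$ occurs in some $F(u,v;y)$, and choose such a pair $(s,y)$ with $\re s + \deg y$ minimal. By minimality, $s$ does not occur in any remainder. So the part of $\vec{F}(y)$ with exponent $s$ solves $\eps\partial_\eps \vec{F} = A_0\vec{F}$, and it vanishes because $s$ is not an eigenvalue. Then $s$ occurs in no $F(u,v;y)$, a contradiction. Thus all exponents satisfy $\re s \ge \kappa$.

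Next, we construct a module, in the manner of Li's regular representations \cite{Li}. Regard $\caly_f(u,\eps)v \coloneqq f(u \otimes v \otimes -)$ as a series whose coefficients are $K'$-valued linear functions of $y$. Let $N$ be the complex span of these coefficients. Expand $f(G_a(w; u \otimes v \otimes y))$ in $\eps$. This shows that for $\xi \in N$ there is a function $G_a(w;\xi,y) \in K'(w)$ with the following properties: its poles lie at $z_j$ and the remaining points $z_l$, its value at infinity is $\chi(a)\xi(y)$, and its expansion at each $z_l$ is $\xi(Y^{[l]}(a,w-z_l)y)$. Since $r \ge 2$, there is at least one such $l$, so this function depends only on $a$, $\xi$ and $y$. Define $(Y(a,x)\xi)(y)$ to be its expansion at $w = z_j + x$. Then \eqref{eq_rational} and the Ward identities at $z_j$ and $z_i$ give
\begin{align}
a_{(n)}\caly_f(u,\eps)v &= \caly_f(u,\eps)a_{(n)}v + \sum_{k \ge 0} \binom{n}{k}\eps^{n-k}\caly_f(a_{(k)}u,\eps)v, \label{eq_commutator} \\
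\caly_f(a_{(-1)}u,\eps)v &= \sum_{k \ge 0} \eps^k a_{(-k-1)}\caly_f(u,\eps)v + \sum_{k \ge 0} \eps^{-k-1}\caly_f(u,\eps)a_{(k)}v \label{eq_iterate}
\end{align}
for $n \in \ZZ$. By \eqref{eq_commutator}, the modes preserve $N$ and satisfy the Borcherds commutator formula. By the bound on the exponents, the $Y(a,x)$ are fields on $N$, and hence they are mutually local.

We check associativity. Let $k$ be large and put $P(w) \coloneqq \prod_{m \neq i}(w - z_m)^k$. Use locality and the definition of the action, first in $w_1$ and then in $w_2$. We find that
\[
\bigl(Y(a,w_1-z_j)Y(b,w_2-z_j)\xi\bigr)(y) \quad \text{and} \quad \xi\bigl(Y^{[l]}(b,w_2-z_l)Y^{[l]}(a,w_1-z_l)y\bigr)
\]
become the same polynomial after multiplication by $P(w_1)P(w_2)(w_1-w_2)^k$. On both sides, the $n$-th products of the two fields are obtained from this polynomial by dividing by $P(w_1)P(w_2)$, differentiating in $w_1$ and setting $w_1 = w_2$. So the identity $Y(a_{(n)}b,x) = Y(a,x)_{(n)}Y(b,x)$ passes from $M_l$ to $N$, and $N$ is a weak $W$-module.

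Equations \eqref{eq_commutator} and \eqref{eq_iterate} give the Jacobi identity for $\caly_f$, and the $L_{-1}$-derivative property holds because $f$ is a solution. Consequently the coefficients of $\eps^s$ in $\caly_f(u,\eps)v$ have generalized weight $s + \wt u + \wt v$, and $N$ is a lower-bounded generalized module. By Theorem \ref{theorem_fusion}, $\caly_f = \eta\caly$ for a morphism $\eta : M_iM_j \to N$. The functional $\ell(x \otimes y) \coloneqq \eta(x)(y)$ satisfies the Ward identities of $\calb'$ by the definition of the action on $N$, and it pulls back to $f$.
\end{proof}
\end{lemma}

We now reduce modulo a prime. The idea is that the moments of the $p$-curvature are polynomials of bounded degree in the positions of the points, whereas the regular object of a finite tensor category is unchanged by collisions. For $p$-curvature, see Katz \cite[Sections 5 and 13]{Kat}.

\begin{proposition}
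\label{proposition_regular}
Suppose that $\calt$ is a finite tensor category. Then $\calb(M_0,M_1)$ is regular singular at infinity for all $M_0, M_1 \in \calt$.

\begin{proof}
Let $P_1, \dots, P_n$ be the indecomposable projective objects of $\calt$. Since $\calb$ is additive and preserves surjections, it suffices to treat the systems $\calb(P_a,P_b)$. We write $t$ for their variable. Let $\delta$ be the sum of their ranks, and put $r \coloneqq \delta + 2$.

First, we choose a prime. Consider the finitely many systems $\calb(M_0, \dots, M_r)$ with all $M_i \in \{P_1, \dots, P_n\}$, and those obtained from them by successive collisions. We fix the following data.
\begin{enumerate}
\item For each system, a basis contained in $U$, and the relations of Lemma \ref{lemma_rank} that express $\nabla_i U$ through $U$.
\item For each collision, a basis of $\calb$ in which the matrix of $D$ is regular at $\eps = 0$ and restricts there to that of $D' + \Omega$. It is obtained by approximating the basis of $\hat\calb$ given by Lemma \ref{lemma_collision}.
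\item For each system with two points, its decomposition into copies of the $\calb(P_a,P_b)$.
\item For each $\calb(P_a,P_b)$, a cyclic vector, and a basis in which the matrix of $D$ is regular at $t = 0$.
\end{enumerate}
These data involve finitely many rational functions. Let $\Lambda \subset \CC$ be a finitely generated ring containing the nonzero coefficients of their numerators and denominators, together with the inverses of these coefficients. We also require $\Lambda$ to contain the eigenvalues of the operators $\Omega$ and of the matrices in (4) at $t = 0$. There are homomorphisms $\Lambda \to \FF_p$ for arbitrarily large $p$, since $\Lambda$ maps to a number field and infinitely many primes split completely in that field. We choose one with $p$ larger than $2^r$ times every rank that occurs, and we reduce all the data.

For each reduced system, the $p$-curvature
\[
\psi \coloneqq D^p - D = \sum_i z_i^p \nabla_i^p
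\]
is linear over $\FF_p(z)$, as is each $\nabla_i^p$. Put $T_k \coloneqq \tr \psi^k$ for $k \ge 1$. We claim that $T_k$ is a polynomial of degree at most $k$ in the $z_i^p$, and that it restricts under each collision to the function $T_k$ of $\calb'$.

Indeed, $\psi$ commutes with every $\nabla_i$, so $T_k$ is a function of the $z_i^p$. By (1), the $\nabla_i$ preserve the span of $U$ over $\FF_p[z_i, z_{ij}^{-1}]$, and also its span over the ring of rational functions of degree at most zero. Both rings are integrally closed, so both contain the traces of all products of the $\nabla_i^p$. Thus $T_k$ has degree at most $kp$, and its poles lie on the hyperplanes $z_{ij} = 0$. By (2), $\psi$ is regular at $\eps = 0$, where it restricts to
\[
(D' + \Omega)^p - (D' + \Omega) = \psi' + (\Omega^p - \Omega).
\]
The last term commutes with $\psi'$, and it is nilpotent because the eigenvalues of $\Omega$ lie in $\FF_p$. For systems with two points, (3) and (4) show in the same way that $T_k$ is regular and vanishes at $t = 0$. This proves the claim.

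Now fix $M_0, \dots, M_r \in \{P_1, \dots, P_n\}$. For $S \subset \{1, \dots, r\}$, evaluate $T_k$ at the point with $z_i = t$ for $i \in S$ and $z_i = 0$ otherwise. For $S = \emptyset$ the value is zero. For $S \neq \emptyset$ it is the function $T_k$ of $\calb(M_{S^c},M_S)$. Here $M_S$ is the fusion product of the $M_i$ with $i \in S$, and $M_{S^c}$ is that of the others, including $M_0$. If $k \le \delta$, then every monomial of $T_k$ omits a variable, so the alternating sum of these values vanishes:
\begin{equation}
\label{eq_alternating}
\sum_{S \neq \emptyset} (-1)^{|S|} \tr\bigl(\psi^k \mid \calb(M_{S^c},M_S)\bigr) = 0 \qquad (1 \le k \le \delta).
\end{equation}

Let $\nu(M,N)$ be the number of nonzero eigenvalues of $\psi$ on $\calb(M,N)$, counted with multiplicity. By (3), at most $\delta$ distinct nonzero eigenvalues occur altogether. So there is a polynomial over $\overline{\FF_p(t)}$ of degree at most $\delta$, without constant term, that takes the value $1$ on all of them. Combining the equations \eqref{eq_alternating} with its coefficients, we obtain
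\begin{equation}
\label{eq_count}
\sum_{S \neq \emptyset} (-1)^{|S|} \nu(M_{S^c},M_S) = 0
\end{equation}
modulo $p$. By the choice of $p$, this equation holds in $\ZZ$.

Extend $\nu$ bilinearly to the real span of $P_1, \dots, P_n$. After normalization, the regular object of $\calt$ is an element $R = \sum_a d_aP_a$ with all $d_a > 0$ and $R^2 = R$, see \cite[Section 6.1]{EGNO}. The left-hand side of \eqref{eq_count} is multilinear in $M_0, \dots, M_r$. Substituting $R$ for every $M_i$ gives
\[
0 = \sum_{S \neq \emptyset} (-1)^{|S|} \nu(R,R) = -\sum_{a,b} d_ad_b\, \nu(P_a,P_b).
\]
Hence $\psi$ is nilpotent on every $\calb(P_a,P_b)$.

Finally, we return to characteristic zero by the argument of Katz. Let $e$ be the cyclic vector in (4), with equation $D^me + f_1D^{m-1}e + \dots + f_me = 0$. If the system is irregular at infinity, then $\lambda \coloneqq \max_i (\deg f_i)/i$ is positive by the Fuchs criterion. These degrees are unchanged by the reduction. In the basis $t^{-i\lambda}D^ie$, the matrix of $D$ is $t^\lambda B$ plus terms of lower degree, where $B$ is a companion matrix that is not nilpotent. Then $\psi$ has leading term $t^{p\lambda}B^p$ and is not nilpotent, a contradiction.
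\end{proof}
\end{proposition}

\section{Cofinite subalgebras}
\label{section_main}

In this section, $V$ is strongly rational and $W \subset V$ is a simple conformal subalgebra. We need two more lemmas. The first is an analogue of the Artin--Tate lemma.

Let $Q$ be the quotient of $V$ by the span of the $a_{(-2)}v$ with $a \in W$ and $v \in V$. It is an $R_W$-module via $a_{(-1)}$, and $E$ exhibits $R_W$ as a direct summand of it. For $a \in W$ and $u,v \in V$, the iterate and commutator formulas give
\begin{equation}
\label{eq_two_point}
\begin{aligned}
Y(a_{(-1)}u,z)v &= a \cdot Y(u,z)v + \sum_{k \ge 0} z^{-k-1}Y(u,z)a_{(k)}v, \\
Y(u,z)a_{(-1)}v &= a \cdot Y(u,z)v + \sum_{k \ge 0} (-z)^{-k-1}Y(a_{(k)}u,z)v
\end{aligned}
\end{equation}
in $Q((z))$. When $W$ is cofinite, we fix a homogeneous basis $u_1, \dots, u_d$ of a complement of $C_1(V)$, where $V$ is regarded as a $W$-module. By \eqref{eq_two_point} and induction on the weights, every $Y(u,z)v$ is then an $R_W[z^{-1}]$-linear combination of the $Y(u_i,z)u_j$ in $Q((z))$.

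\begin{lemma}
\label{lemma_generation}
If $W$ is cofinite, then $R_W$ is a finitely generated algebra.

\begin{proof}
Let $\mathfrak{m} \subset R_W$ be the ideal of elements of positive weight. Let $\vec{F}$ be the vector with entries $z^{\wt u_i + \wt u_j}Y(u_i,z)u_j \in Q[[z]]$. Apply \eqref{eq_two_point} repeatedly to $Y(L_{-1}u_i,z)u_j$. By homogeneity, we obtain
\[
z\partial_z\vec{F} = (A_0 + A_1(z))\vec{F},
\]
where $A_0$ is a complex matrix and $A_1(z)$ has entries in $\mathfrak{m}[z]$. The matrix $n - A_0$ is invertible for large $n$. Hence $\vec{F}$ is a polynomial modulo $\mathfrak{m}Q$, and then also modulo $\mathfrak{m}^2Q$. It follows that the degree of $Y(u,z)v$ modulo $\mathfrak{m}^2Q$ is bounded independently of $u$ and $v$. That is, $C_n(V)$ maps into $\mathfrak{m}^2Q$ for some $n$. So $Q/\mathfrak{m}^2Q$ is finite dimensional, and so is its direct summand $R_W/\mathfrak{m}^2$.
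\end{proof}
\end{lemma}

If $W$ is $C_2$-cofinite, then every $W$-module has finite length and is $C_1$-cofinite \cite{Hu09}. In this case $\rep W = \calt$ is rigid by Lemma \ref{lemma_dual}, so Theorem \ref{theorem_mcrae} applies.

\begin{lemma}
\label{lemma_dimension}
If $V$ is positive and $W$ is $C_2$-cofinite, then $\dim_W V \neq 0$.

\begin{proof}
We use the notation of Section \ref{section_finiteness} with $A = V$. The Frobenius coproduct $\Delta : A \to H$ is a bimodule map, so it is $H$-linear by commutativity. The $H$-linear morphism $\gamma_{X^*}\Delta$ corresponds to an $H$-linear morphism $XA \to AX$, which is the unnormalized form of the projector of Kirillov and Ostrik \cite{KO}. Composing it with the unit of $A$ and with $E$ gives $h_{V,X}$. By Lemma \ref{lemma_local}, $h_{V,X}$ therefore factors through a $V$-module.

Suppose $\dim_W V = 0$. Let $X$ be an indecomposable $W$-module on which $h_{V,X}$ is not nilpotent. Then $h_{V,X}$ is invertible, so $X$ is a direct summand of an irreducible $V$-module. Moreover, $X \not\cong W$ since $h_{V,W} = 0$. As $V$ is positive and $\ker E$ has only positive weights, the Krull--Schmidt theorem shows that $X$ has only positive weights.

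For large $n$, the operators $h_{V^n,X_\alpha} = (h_{V,X_\alpha})^n$ in Theorem \ref{theorem_mcrae}(2) therefore vanish on all weight spaces of weight at most zero. Hence $q^{\mathsf{c}/24}\ch_{V^n}(-1/\tau) \to 0$ as $\tau \to i\infty$ along the imaginary axis. On the other hand, $V$ is a quotient of $V^n$, so on this axis
\[
\ch_{V^n}(-1/\tau) \ge \ch_V(-1/\tau) = \sum_N S_{V,N}\ch_N(\tau),
\]
where $N$ runs over the irreducible $V$-modules. After multiplication by $q^{\mathsf{c}/24}$, the right-hand side tends to $S_{V,V}$, which is nonzero by \cite{Hu08}. This is a contradiction.
\end{proof}
\end{lemma}

We can now prove our main result.

\begin{theorem}
\label{theorem_main}
Let $V$ be a strongly rational vertex operator algebra, and let $W \subset V$ be a simple conformal subalgebra.
\begin{enumerate}
\item $W$ is $C_2$-cofinite if and only if it is cofinite in $V$. In this case, $\rep W$ is a factorizable finite ribbon category.
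\item $W$ is strongly rational if and only if it is cofinite in $V$ and $\dim_W V \neq 0$.
\item If $V$ is positive, then $W$ is strongly rational if and only if it is cofinite in $V$.
\end{enumerate}

\begin{proof}
We have seen that a $C_2$-cofinite subalgebra is cofinite and has a rigid module category, which is factorizable by Theorem \ref{theorem_mcrae}(1).

Conversely, suppose that $W$ is cofinite. Since $V \cong V'$, we have $V \in \calt$. By Theorems \ref{theorem_fusion} and \ref{theorem_tensor}, $V$ is a commutative Frobenius algebra in a braided tensor category of moderate growth. Its local modules in $\calt$ are $V$-modules, and their direct summands lie in $\calt$. So they form a semisimple category with finitely many simple objects. By Theorem \ref{theorem_finite}, $\calt$ is finite.

Let $\chi : R_W \to \CC$ be an algebra homomorphism, and put $\phi \coloneqq \chi E : V \to \CC$. By \eqref{eq_two_point}, the assignment $v \otimes u \mapsto \phi(Y(u,z)v)$ defines a solution of $\calb(V,V)$ with values in $\CC((z))$. This system is regular singular at zero by Lemma \ref{lemma_rank}, so the series $\phi(Y(u_i,z)u_j)$ converge near zero. They satisfy a linear system with coefficients in $\CC[z^{-1}]$, so they extend to holomorphic functions on $\CC^\times$. They have polynomial growth at infinity by Proposition \ref{proposition_regular}. Thus they are Laurent polynomials.

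Every $\phi(Y(u,z)v)$ is a $\CC[z^{-1}]$-linear combination of these, so its degree is bounded independently of $u$ and $v$. Hence $\phi$ vanishes on $C_n(V)$ for some $n$, and therefore on all vectors of sufficiently large weight. For $a \in R_W$ homogeneous of positive weight, this gives $\chi(a)^k = \chi(a^k) = 0$ for large $k$. So the augmentation is the only homomorphism $R_W \to \CC$. By Lemma \ref{lemma_generation} and the Nullstellensatz, $R_W$ is finite dimensional. This proves (1).

The ``if'' part of (2) follows from (1) and Theorem \ref{theorem_mcrae}(3). If $W$ is strongly rational, then $V$ is a simple algebra in a fusion category, and so it is separable \cite{KZ}. By the Frobenius property, the bimodule maps $V \to VV$ form a space of dimension $\dim \Hom(\one,V) = 1$, which is spanned by $\Delta$. Hence $\mu\Delta \neq 0$. Since $V$ is commutative with trivial twist, $\mu\Delta = (\dim_W V)\,\id$. This proves (2). Statement (3) follows from (1), (2) and Lemma \ref{lemma_dimension}.
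\end{proof}
\end{theorem}

\begin{corollary}
Let $V$ be positive, and let $W \subset V$ be simple and cofinite. Then the category $\cala$ of all modules over the algebra $V$ in $\rep W$ is a fusion category, and there is a braided equivalence
\[
\rmz(\cala) \simeq \rep W \boxtimes (\rep V)^{\mathrm{rev}}.
\]
In particular, $\rep W \simeq \rmz(\cala)$ if $V$ is holomorphic.

\begin{proof}
By Theorem \ref{theorem_main} and its proof, $V$ is a connected \'etale algebra in the modular fusion category $\rep W$, and its local modules form $\rep V$. The statement is then \cite[Corollary 3.30]{DMNO}.
\end{proof}
\end{corollary}

For $W = V^G$, the category $\cala$ is the $G$-braided category of twisted modules \cite{McR1}. In general, it is the fusion category that takes the place of the group.

\begin{remark}
Suppose that $V$ is positive and is a finite direct sum of simple modules over a conformal subalgebra $W$. Then $W$ is semisimple and indecomposable as a module over itself, and hence simple. By Theorem \ref{theorem_main}, $W$ is strongly rational if and only if each of these finitely many simple modules is $C_1$-cofinite.
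\end{remark}

\end{document}
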